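\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\sC}{\mathsf{C}}
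\newcommand{\sE}{\mathsf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\Rhom}{\mathbf{R}\mathcal{H}om}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\tr}{tr}

\title[Stable pairs in imprimitive curve classes]{Stable pairs on holomorphic symplectic 4-folds\\ in imprimitive curve classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Cao, Oberdieck and Toda conjectured that the reduced stable pair invariants of a holomorphic symplectic 4-fold compute its Gopakumar-Vafa type invariants. We prove the genus 0 part of their conjecture for every such 4-fold, every curve class and every stability chamber. The genus 1 part was stated only for primitive classes. We extend it to all classes and prove the extension. In both genera the invariants are integers.
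\end{abstract}
\maketitle

\section{Introduction}

\subsection{Gopakumar-Vafa invariants}
Let $X$ be a smooth projective 4-fold with a holomorphic symplectic form $\sigma$, and let $\GW_{g,\beta}(\gamma_1,\ldots,\gamma_l)$ be its reduced primary Gromov-Witten invariants. Cao, Oberdieck and Toda \cite{COT1} define genus 0 Gopakumar-Vafa invariants by
\begin{equation}\label{def0}
\GW_{0,\beta}(\gamma_1,\ldots,\gamma_l)=\sum_{k|\beta}k^{l-3}\,n_{0,\beta/k}(\gamma_1,\ldots,\gamma_l).
\end{equation}
If $H_2(X,\BZ)$ has torsion, the subscript $\beta/k$ means the sum over all $\beta'$ with $k\beta'=\beta$. For primitive $\beta$ they also define invariants in genus 1 and 2. We extend the first of these as follows. Write $\sigma_i(k)=\sum_{a|k}a^i$, and let $\varphi$ be Euler's function.

\begin{defi}\label{def1}
For any non-zero $\beta$ and $\gamma\in H^4(X,\BZ)$, define $n_{1,\beta}(\gamma)$ by
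\[
\GW_{1,\beta}(\gamma)=\sum_{k|\beta}\Big(\sigma_1(k)\,n_{1,\beta/k}(\gamma)-\frac{b(k)}{24}\,n_{0,\beta/k}(\gamma,c_2(X))\Big),
\qquad \sum_{k\geqslant1}\frac{b(k)}{k^s}=\frac{\zeta(s)\zeta(s-1)}{\zeta(s-2)}.
\]
\end{defi}
For primitive $\beta$ this is the definition in \cite{COT1}.

\subsection{GV/Pairs correspondence}
Fix an ample divisor $\omega$. Let $P^t_{n,\beta}(\gamma_1,\ldots,\gamma_l)$ be the reduced invariants of $Z_t$-stable pairs with curve class $\beta$ and Euler characteristic $n$ (see \S\ref{sec:def}). The main conjecture of \cite{COT2} has four parts. The invariants should vanish for $n\geqslant2$ and equal $n_{0,\beta}$ for $n=1$. For primitive $\beta$, they should equal $n_{1,\beta}$ for $n=0$ and $n_{2,\beta}$ for $n=-1$. That paper proves the conjecture for primitive classes on a product of two $K3$ surfaces and treats several special imprimitive classes. Our result has no hypothesis on $X$ or $\beta$.

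\begin{thm}\label{main}
Let $X$ be a projective holomorphic symplectic 4-fold and $\beta\in H_2(X,\BZ)$ any non-zero class. Let $n\geqslant0$ and let $t>n/(\omega\cdot\beta)$ be generic. There is an orientation for which the following hold.
\begin{enumerate}
\item If $n\geqslant2$, then $P^t_{n,\beta}(\gamma_1,\ldots,\gamma_l)=0$.
\item If $n=1$, then $P^t_{1,\beta}(\gamma_1,\ldots,\gamma_l)=n_{0,\beta}(\gamma_1,\ldots,\gamma_l)$.
\item If $n=0$, then
\[
P^t_{0,\beta}(\gamma)=\sum_{k|\beta}\sigma_2(k)\,n_{1,\beta/k}(\gamma)
=\sum_{k|\beta}\Big(k\varphi(k)\,\GW_{1,\beta/k}(\gamma)+\frac1{24}\,n_{0,\beta/k}(\gamma,c_2(X))\Big).
\]
\end{enumerate}
For integral insertions, $n_{0,\beta}(\gamma_1,\ldots,\gamma_l)$ and $n_{1,\beta}(\gamma)$ are integers.
\end{thm}

This proves parts (1)--(3) of the conjecture, which include everything it asserts about imprimitive classes. The first equality in (3) is the formula speculated in \cite[\S2.5]{COT2}, where no general definition of $n_{1,\beta}$ was available. We do not treat the case $n=-1$.

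\subsection{Examples}
On a product of two $K3$ surfaces, $n_{0,\beta}(\gamma,c_2(X))=0$ by \cite[Prop.~5.1]{COT1}. So $P^t_{0,\beta}(\gamma)=\sum_{k|\beta}k\varphi(k)\GW_{1,\beta/k}(\gamma)$ in every class.

Consider next the Lagrangian plane in $\Hilb^2(K3)$ studied in \cite[\S4.2]{COT2}, with local model $T^*\BP^2$. Here $c_2=-3H^2$. By \cite[\S6]{COT1}, $\GW_{1,d}(H^2)=(-1)^{d-1}d/8$, and $n_{0,d}(H^2,H^2)$ is $1,-1,0,0,\ldots$ for $d=1,2,3,4,\ldots$. Theorem \ref{main} gives
\[
P^t_{0,d}(H^2)=\frac{d^2-1}{8}\quad(d\text{ odd}),\qquad P^t_{0,d}(H^2)=0\quad(d\text{ even}).
\]
This agrees with the values $0,0,1$ computed for $d\leqslant3$ in \cite{COT2}.

\subsection{Earlier work and method}
The strategy comes from Pardon \cite{Par}: reglue neighbourhoods of curves along a divisor until all curves move in the expected dimension. The closest earlier work is by Karpov and Thimm \cite{KaT}. Using Karpov's orientations and analytic virtual classes \cite{Ka1,Ka2}, they carry out Pardon's programme for Calabi-Yau 4-folds and prove the GW/PT correspondence of \cite{CMT}. That correspondence concerns the ordinary invariants, which vanish on our $X$. The three types of curves in \S\ref{sec:gen}, and the use of a logarithm to discard disconnected curves, both appear in \cite{KaT}. The local contributions of these curves go back to \cite{KP,CMT}.

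Our proof is algebraic and does not use the results of \cite{KaT,Ka1,Ka2}. This lets us work with the Kiem-Park reduced class and with every $t$. We construct one formal family containing the twistor deformation of $X$ (\S\ref{sec:fam}) and equip its moduli spaces with virtual classes (\S\ref{sec:vir}). We then compute both theories in this family (\S\ref{sec:pairs}, \S\ref{sec:gw}). Products of classes vanish on the twistor line. This turns the meeting recursion of \cite{KP} into the Euclidean algorithm, which is the source of $\varphi$.

\subsection{Notation and convention}
Chow groups have rational coefficients unless stated otherwise. We use intersection theory and virtual classes for schemes and Deligne-Mumford stacks of finite type over a regular excellent $\BC$-algebra; the constructions are the same as over a field (cf.\ \cite[\S20.1]{Ful}). A formal scheme over a base is \emph{smooth} if it is \'etale locally a completion of affine space along a closed subset. For duality on formal schemes see \cite{AJL}. Forms and vector fields on a family of 4-folds are relative to the base.

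\section{Definitions and preliminaries}\label{sec:def}

\subsection{$Z_t$-stable pairs}
Let $F$ be a one dimensional sheaf with a section $s$, and put $\mu(F)=\chi(F)/(\omega\cdot[F])$. Following \cite{CT}, $(F,s)$ is \emph{$Z_t$-stable} if all non-zero subsheaves of $F$ have slope $<t$ and all non-zero quotients of $\operatorname{coker}s$ have slope $>t$.

We fix $n\geqslant0$ and an effective class $\beta$. We may assume that $\omega$ is very ample and $t$ is irrational. Put $d=\omega\cdot\beta$, so that $t>n/d\geqslant0$. All the moduli spaces $P^t_{n'}(X,\beta')$ are then projective \cite{CT,LP}.

Stability can be checked on each connected component of the support. If $(F,s)$ is stable and non-zero, then $F$ is pure and the image of $s$ is $\oO_{C'}$ for a non-empty curve $C'$. Since $t>0$,
\begin{equation}\label{chi}
\chi(F)\geqslant\chi(\oO_{C'}),\quad\text{with equality only if }F=\oO_{C'}.
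\end{equation}

\subsection{Reduced virtual classes}
For $I=(\oO_X\to F)$, the tangent complex $\BT=\RHom(I,I)_0[1]$ has a self-dual resolution $V\to E\to V^\vee$ on the moduli space. The intrinsic normal cone gives an isotropic cone $\mathfrak c\subset E$. Given an orientation, the Oh-Thomas class \cite{OT} is $\sqrt e(E,\mathsf s)[\mathfrak c]$, where $\mathsf s$ is the tautological section. If $K\subset E$ is an isotropic subbundle orthogonal to $\mathsf s$, then \cite[Lem.~4.5]{KiP} gives
\begin{equation}\label{red}
\sqrt e(E,\mathsf s)=e(K,\mathsf s)\circ\sqrt e(K^\perp/K,\mathsf s).
\end{equation}

Define $\kappa\in H^1(T_X)$ by $\iota_\kappa\sigma=\omega$. The obstruction to deforming $I$ along $\kappa$ is Serre dual to the cosection used in \cite{COT2}. It spans a trivial isotropic line bundle $K\subset E$, and the reduced class \cite[Def.~8.7]{KiP} is
\[
[P^t_n(X,\beta)]^{\vir}=\sqrt e(K^\perp/K,\mathsf s)[\mathfrak c]\in A_{n+1}(P^t_n(X,\beta)).
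\]
For stable maps, the reduced class is obtained by intersecting the cone with the zero section inside the kernel of the cosection given by $\sigma$ \cite{KiL}.

A \emph{Lagrangian} is a self-dual triangle $\Lambda\to\BT\to\Lambda^\vee[-2]$. It determines an orientation. We use the convention that on an unobstructed moduli space $\Lambda=H^0(\BT)$ yields the fundamental class. Exchanging a graded piece $A$ of $\Lambda$ for its dual changes the orientation by $(-1)^{\operatorname{rk}A}$.

\subsection{The Chow variety}
\begin{lem}\label{div}
There is a divisor $D\in|a\omega|$, for some $a$, which contains no curve of degree $\leqslant d$ and for which $C\mapsto C\cdot D$ is injective on effective 1-cycles of degree $\leqslant d$.
\end{lem}
\begin{proof}
A general hypersurface of large degree contains no curve of degree $\leqslant d$. Let $D$ be a union of more than $4d^2$ such hypersurfaces, no five of which meet. Each curve meets $D$ in more than $d^2$ points. Two cycles of degree $\leqslant d$ without common components meet in at most $d^2$ points. Now cancel common components.
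\end{proof}

The Chow variety of cycles of class $\beta$ thus maps homeomorphically onto a closed subset
\[
Z\subset\Sym^{D\cdot\beta}(D)\subset\BP,
\]
where $\BP$ is a projective space. The universal cycle has a class in $H^6(Z\times X,\BZ)$, and slant product gives $\tau:H^m(X,\BZ)\to H^{m-2}(Z,\BZ)$. The invariants $P^t_{n,\beta}$ and $\GW_{g,\beta}$ are the integrals of $\prod_i\tau(\gamma_i)$ over $[P^t_n(X,\beta)]^{\vir}$ and $[\overline M_{g,0}(X,\beta)]^{\vir}$.

\section{A transverse family}\label{sec:fam}

\subsection{Regluing}
Let $\rho:W\to\BP$ be a torsor under a vector bundle with $W$ affine (Jouanolou's device). Let $\Gamma\subset W\times X$ be the set of $(w,x)$ such that $\rho(w)\in Z$ and $x$ lies on the corresponding cycle. It is proper over $W$ with fibres of dimension $\leqslant1$. The subset $\Gamma_D=\Gamma\cap(W\times D)$ is finite over $W$, hence affine.

By the Bogomolov-Tian-Todorov theorem, $X$ has a formal deformation $X_u$ over $\BC[[u]]$ with Kodaira-Spencer class $\kappa$. Extend $\sigma$ to a form $\tilde\sigma$ on it, and put $\Omega=\tilde\sigma^2/2$. Let $\fX'$ and $\fU$ be the completions of $W\times X_u$ along $\Gamma$ and $\Gamma_D$. Since $\fU$ is smooth and affine, it is a trivial deformation in $u$. Fix a trivialization. It extends $D$ to a Cartier divisor $\fD$ on $\fU$, hence on $\fX'$, with a morphism $\fD\to D$.

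Let $\Gamma^+\subset W\times X$ be defined by $I_\Gamma^{10d}$. The $\oO(W)$-module $H^1(\Gamma^+,\Omega_X^2|_{\Gamma^+})$ is finitely generated. It is generated by polar parts along $D$, because $\Gamma\setminus\Gamma_D$ is affine. So we can choose
\[
\eta_1,\ldots,\eta_r\in H^0(\fU,\Omega^2(*\fD))
\]
whose polar parts generate it. Define vector fields $\xi_i$ by $\iota_{\xi_i}\Omega=d\eta_i$, and put $\xi=\sum v_i\xi_i$ with formal variables $v_1,\ldots,v_r$.

Let $\fX$ be obtained from $\fX'\times\Spf\BC[[v]]$ by regluing along $\fD$ with $\exp(\xi)$. That is, modulo each power of $(v)$, its functions are the sections $f$ of $\oO_{\fX'}(*\fD)[v]$ for which $\exp(\xi)f$ has no pole on $\fU$. Approximating the $\eta_i$ locally on $\fX'$ shows that this is a locally trivial deformation. It contains the divisor $\fD$. Since $\xi$ preserves $\Omega$, the form $\Omega$ is a volume form on $\fX$.

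Differentiating $\exp(\xi)$, we find that the Kodaira-Spencer class of $\partial/\partial v_i$, viewed in $H^1(\Omega^3)$, is up to sign the polar part of
\begin{equation}\label{ks}
d\tilde\eta_i,\qquad \tilde\eta_i=\sum_{k\geqslant0}\frac{(\mathrm{Lie}_\xi)^k\eta_i}{(k+1)!}\equiv\eta_i\mod(v).
\end{equation}

\subsection{Moduli spaces}
Put $B=\Spec\oO(W)[[u,v]]$. Let $\Spf R$ be the completion of $W\times\BP\times\BA^{1+r}$ along $\{y=\rho(w),\,u=v=0\}$, where $y$ denotes the point of $\BP$. Let $J$ be the ideal of this locus, so $R/J=\oO(W)$. The scheme $\cS=\Spec R$ is regular and excellent. We always use continuous differentials of $R$, so $\Omega_{\cS/B}=y^*\Omega_\BP$. For spaces of finite type over $\cS$, \emph{all dimensions are normalized by subtracting $\dim B$}.

Pull $\fX$ back to $\Spf R$. Every closed formal subscheme which is adic over $\Spf R$ is projective, with ample divisor $\fD$. By Grothendieck's existence theorem it comes from a projective $\cS$-scheme $Y$ with fibres of dimension $\leqslant1$. Let $\cX$ be the union of these $Y$. Its completion along any $Y$ is smooth of relative dimension 4 over $\cS$. Indeed this holds at the points over $V(J)$, to which all other points specialize. Vector bundles, forms and cohomology classes on $\fX$ restrict to each $Y$.

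A family $O$ of pure sheaves $F$, or of stable maps $f$, on $\cX$ defines a morphism $O\cdot\fD$ from its base $\Spec A$ to a symmetric power of $D$. To construct it, take locally on the base an equation $z$ of $\fD$. The completion of $F$ or $\mathbf Rf_*\oO$ along $\fD$ is a perfect $A[[z]]$-module, locally free after inverting $z$. So the traces of functions satisfy the identities defining a point of a symmetric power, and we set $z=0$.

Our moduli problems parametrize tuples $(O_1,\ldots,O_k)$. Each $O_i$ is a non-zero $Z_t$-stable pair or a non-constant stable map, and carries a positive integer \emph{weight} $m_i$. We fix the Euler characteristics, genera and numbers of markings, and impose
\begin{equation}\label{inc}
\sum_i m_i\,(O_i\cdot\fD)=y.
\end{equation}
Let $M$ be the corresponding moduli space on $X$, with $\sum m_i[O_i]=\beta$ in place of \eqref{inc}.

\begin{prop}\label{rep}
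Each such problem is represented by a proper Deligne-Mumford stack $\cM$ over $\cS$. Its restriction to $\{v=0\}$ lies scheme theoretically over $\{u=v=0\}$, and is the flat base change of $W\times M\to W\times\BP$ to $\Spec R/(u,v)$.
\end{prop}
\begin{proof}
Modulo $J$ the problem is represented by $M\times_\BP W$, by Lemma \ref{div}. Its universal objects are killed by a power $\mathcal I^a$ of an ideal of definition. Modulo $J^m$, all families are therefore killed by $\mathcal I^{am}$ and live on a fixed projective scheme. We obtain a formal stack which is proper and adic over $\Spf R$. The image of its universal curves is again adic, so it comes from some $Y$. For every $Y'\supset Y$, the moduli stacks on $Y$ and $Y'$ are proper over $\cS$ and have the same completion. Hence they are equal, and this stack is $\cM$.

Suppose a family of class $\beta'\neq0$ exists on $X_u$ over an Artin $\BC[[u]]$-algebra $A$. Its de Rham cycle class is horizontal and lies in $F^3H^6$ \cite{Bl}. So in $A$ we have
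\[
0=\int_{\beta'}\tilde\sigma=\pm(\omega\cdot\beta')\,u+O(u^2),
\]
and $u=0$. The last assertion now holds after completion, hence holds.
\end{proof}

We write $\pi$ for the maps $\cM\to\cS$ and $M\to Z$. The family $\fX$ does not depend on $y$, and \eqref{inc} only solves for $y$. So the deformation theory of $\cM$ \emph{relative to $B$} is the usual deformation theory of the objects $O_i$.

\subsection{General curves}\label{sec:gen}
\begin{lem}\label{span}
Let $Y$ be a subscheme of a geometric fibre of $\cX$, of dimension 1 and degree $\leqslant10d$. Then the $\tilde\eta_i$ span $H^1(Y,\Omega^2_\cX|_Y)$.
\end{lem}
\begin{proof}
Extend $Y$ flatly over a discrete valuation ring dominating a closed point of $\cS$. The special fibre is supported on $\Gamma$ and has length $\leqslant10d$ at its generic points. Up to embedded points, which do not affect $H^1$, it therefore lies in $\Gamma^+$. On these schemes $H^1$ is right exact and commutes with base change. Apply \eqref{ks} and Nakayama's lemma.
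\end{proof}

Consider the following types of curves $C$, with normal bundle $N$.
\begin{enumerate}
\item[(a)] $C=\BP^1$ and $N=\oO\oplus\oO(-1)^{\oplus2}$.
\item[(b)] $C$ is a union of two smooth rational curves meeting in one node, $N=\oO\oplus\oO(-1,0)\oplus\oO(0,-1)$, and the map from $N$ to the smoothing line $T^1$ of the node is non-zero on each summand.
\item[(c)] $C$ is smooth of genus 1 and $N=L_1\oplus L_2\oplus L_3$, where $L_1,L_2\in\mathrm{Pic}^0(C)$ are linearly independent over $\BZ$ and $L_1L_2L_3=\oO$.
\end{enumerate}
The components of a curve of type (b) have type (a).

\begin{prop}\label{trans}
Let $C$ be the support of a cycle satisfying \eqref{inc} in a geometric fibre over $x\in\cS$. Write $\dim x$ for the dimension of the closure of $x$.
\begin{enumerate}
\item If $C$ has $h$ connected components, then $\dim x\leqslant h$, with equality only if all have type (a).
\item If $C$ is connected and $\dim x=0$, then $C$ has type (a), (b) or (c).
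\end{enumerate}
\end{prop}
\begin{proof}
Take a flat family of reduced projective curves $C'$ over a smooth stack $H$. Consider the stack of maps $f:C'\to\cX$ which are birational onto their image $C$ and satisfy \eqref{inc} with given weights. The $\oO_C$-linear map
\[
d:I_C\Omega^2/I_C^2\Omega^2\to\Omega^3|_C\cong T_\cX|_C
\]
is surjective at smooth points. By \eqref{ks} and Lemma \ref{span}, the Kodaira-Spencer classes span the obstruction space $H^1(f^*T_\cX)$. By the Jacobian criterion, the stack is regular of dimension $\dim H+4\chi(\oO_{C'})$.

Suppose $C$ is connected with $c$ irreducible components of geometric genera $g_i$. Glue their normalizations along a spanning tree to obtain a seminormal curve $C'$. This uses at most $2(c-1)$ points, so the dimension is at most
\[
\sum(3g_i-3)+2(c-1)+4\Big(1-\sum g_i\Big)=2-c-\sum g_i.
\]
For disconnected curves these bounds add. The bound is $1$ for one rational component, $0$ for one elliptic or two rational components, and negative otherwise. If $f$ is not an embedding in these cases, it factors through the curve obtained by collapsing a length two subscheme of $C'$ to a point. Such subschemes have at most 2 moduli, and $\chi(\oO)$ drops by 1. So the dimension drops by at least 2.

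It remains to control $N$. The subscheme defined by $I_C^3$ has degree $\leqslant10d$. By Lemma \ref{span}, every class from $H^1(I_C^2\Omega^2/I_C^3\Omega^2)$ is realized by a combination of the $\partial/\partial v_i$. Such a deformation preserves $C$ and reglues $N$ through the map $I_C^2\Omega^2/I_C^3\Omega^2\to\mathfrak{sl}(N)$. This map is surjective at smooth points by the Poincar\'e lemma. Thus every first order deformation of $N$ with fixed determinant occurs, together with a framing at the node if there is one. So conditions on $N$ and $N\to T^1$ hold in their expected codimension. Types (a), (b), (c) describe the very general such data. On $\BP^1$, any other bundle of rank 3 and degree $-2$ has $h^1(\mathcal End\,N)\geqslant2$, so it occurs in negative dimension.
\end{proof}

Let $\cZ\subset\cS$ be the union of the images of the finitely many moduli spaces used below. Removing a closed subset of negative dimension does not change $A_i(\cZ)$ for $i\geqslant0$, and we do this freely when computing there. Define
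\[
\sR(k)\in A_1(\cZ),\qquad \sE(k),\ \sM(i,j)\in A_0(\cZ)
\]
as the pushforwards of the following loci: curves of type (a) with weight $k$; curves of type (c) with weight $k$; ordered pairs of curves with weights $i,j$ which are the components of a curve of type (b). These are cycles with integer coefficients. They vanish when a weight exceeds $d$, so all sums below are finite.

\section{Virtual classes}\label{sec:vir}

\subsection{Obstruction theories}
Stable maps to $\cX$ have the usual perfect obstruction theory relative to $B$ \cite{BF}. For a pair, $\Rhom(I,I)_0$ is supported on the curve, so $\BT$ is perfect and self-dual.

The dual $I^\vee$ has cohomology $\oO$ in degree 0 and $\mathcal Ext^3(F,\oO)$ in degree 2, and no other. In a deformation of $I^\vee$, both sheaves therefore deform flatly. Hence deformations of the pair are the same as deformations of $I$ with trivialized determinant. The Atiyah class then gives a symmetric obstruction theory relative to $B$, as in \cite{HT,CT}.

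\begin{lem}
The relative intrinsic normal cone is isotropic.
\end{lem}
\begin{proof}
This is a version with supports of an argument of Park \cite{Pa2} (see also \cite{Ka2}). Embed the moduli space locally in a smooth $\cS$-scheme, with ideal $\fa$. The quadratic form on the normal cone is $\int\tr(\mathrm{ob}^2)\,\Omega\in\fa^2/\fa^3$, where $\mathrm{ob}$ is the obstruction to extending $I$ modulo $\fa^2$. It suffices to show that it vanishes in each Artin local quotient $A$ of a local ring of $\oO/\fa^3$.

The complex $I$ lives on $\cX_{A/\fa}$ and is trivialized off a curve $C$. Its second Chern character in Hodge filtered de Rham cohomology relative to $A$ lies in
\[
H^4_C\big(\cX_A,\ \fa^2\oO\to\fa\,\Omega^1\to\Omega^2\to\cdots\big).
\]
Its leading term is half the trace of the square of the Atiyah class, whose $\fa/\fa^2$-component is $\mathrm{ob}$. So its image in $H^4_C(\oO_{\cX_A})$ is $\pm\frac12\tr(\mathrm{ob}^2)$. The map to this group factors through $H^4_C(\Omega^\bullet_{\cX_A})$. That group is zero, since de Rham cohomology with supports in codimension 3 starts in degree 6.
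\end{proof}

\subsection{Orientations}
Karpov \cite{Ka1} orients analytic families of pairs by topological methods. We give an algebraic construction, modelled on the standard orientation for the canonical bundle of a 3-fold.

\begin{prop}\label{ori}
Let $(F,s)$ be a flat family of pairs on a smooth formal 4-fold with a volume form, over a Noetherian $\BC$-scheme $S$. Assume the fibres of $F$ are pure of dimension one and its support is projective over $S$. A sufficiently high power $L$ of a relatively ample line bundle determines an orientation of $\BT$, compatible with base change and disjoint unions. At the structure sheaf of a smooth curve, it is given by the Lagrangian $\RG(N)$.
\end{prop}
\begin{proof}
The complex $\BT$ has a self-dual filtration with pieces $\RG(F)$, $\RHom(F,F)[1]$ and $\RG(F)^\vee[-2]$. So it suffices to orient the middle piece. Let $Y_0$ be the Fitting support of $F$ and $Y_1$ its first order neighbourhood. Take $L$ so ample that its sections embed $Y_1$ and surject onto the sections over each fibre. In Steps 1--3, $S$ is the spectrum of a field or a discrete valuation ring.

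\emph{Step 1: changing the 4-fold.}
Call a smooth formal 4-fold $V$ along $Y_0$ a \emph{thickening} if the first order neighbourhood of $Y_0$ in it is identified with $Y_1$. Then $K_V|_{Y_0}$ is trivialized, so $K_V$ has a unique square root trivialized on $Y_0$. Thus $\RHom_V(F,F)=\RHom_V(F,F\otimes K_V^{1/2})$ is self-dual.

Cover $Y_0$ by two affine opens $U_1,U_2$. Every thickening is obtained from the given one by regluing over $U_1\cap U_2$ with an automorphism trivial on $Y_1$. This automorphism is unique up to such automorphisms over $U_1$ and $U_2$. The three groups involved are pro-unipotent, so the logarithm identifies them with linear spaces. Double covers of affine spaces are constant. Hence the orientations of all thickenings are canonically identified.

\emph{Step 2: a fibration.}
Call a map $p:Y_1\to\BP^3_S$ given by four sections of $L$ \emph{good} if it is injective on geometric points and has surjective differential everywhere. A general $p$ is good. Indeed, on each fibre the secant variety has dimension $\leqslant3$, and at each point the differential, a $3\times4$ matrix, drops rank in codimension 2.

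Extend a good $p$ to the given thickening over $U_1$ and over $U_2$. By formal smoothness, the two extensions differ on the overlap by an automorphism trivial on $Y_1$. Regluing gives a thickening $V$ with a smooth map $p:V\to\BP^3_S$. Any two such $(V,p)$ differ by regluing with an automorphism preserving $p$, so they are joined by a family over $\BA^1$.

\emph{Step 3: a Lagrangian.}
The fibre product $Q=V\times_{\BP^3}V$ is smooth of dimension 5. The diagonal $\Delta$ is a Cartier divisor in it with the same underlying space. As $K_Q(\Delta)|_\Delta=K_V$, there is a unique square root $\mathcal A$ of $K_Q(\Delta)$ extending $K_V^{1/2}$. The resolution
\[
0\to\mathcal A^{-1}\otimes K_Q\to\mathcal A\to\Delta_*K_V^{1/2}\to0
\]
is symmetric under Grothendieck duality and invariant under exchange of the two factors. This exchange carries $F^\vee\boxtimes F$ to its dual. Applying $\RG(V\times V,(F^\vee\boxtimes F)\otimes-)[1]$ therefore gives a Lagrangian of $\RHom_V(F,F)[1]$. By Steps 1 and 2, the resulting orientation depends only on $p$.

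\emph{Step 4: gluing.}
Over a field, every good $p$ is a specialization of the generic one along a discrete valuation ring. So the orientation is independent of $p$. For general $S$ we have now chosen an orientation at every point, compatibly with specialization. Since $S$ is Noetherian, these choices form a section of the orientation cover. For a disjoint union the Lagrangian is a direct sum.

\emph{Step 5: smooth curves.}
Let $F=\oO_C$ with $C$ smooth, and choose $p$ embedding $C$. Put $N'=N/T_p$, where $T_p=\ker dp$. It is the normal bundle of $C$ in $\BP^3$. The cohomology sheaves of $\Rhom(F,F)$ are the $\wedge^iN$, and our Lagrangian picks out the subsheaves $T_p\otimes\wedge^{i-1}N'$. It differs from the Lagrangian with pieces $\oO_C$ and $N$ by exchanging $\RG(\oO_C)$ and $\RG(N')$ for their duals. As $\chi(N')=4\deg L|_C$, the sign is $(-1)^{\chi(\oO_C)}$. In $\BT$, the piece $\RG(\oO_C)[1]$ cancels $\RG(F)$. We finish by multiplying all orientations by $(-1)^{\chi(F)}$.
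\end{proof}

We fix $L=\oO(a\fD)$, with $a$ large enough for our moduli spaces and for the finitely many auxiliary families in Lemma \ref{ell}. Every $\cM$ parametrizing a tuple of pairs, or a tuple of maps, now has a virtual class relative to $B$ \cite{BF,OT,Pa1}. A pair contributes $\chi(F)$ to its dimension, and an unmarked map of genus $g$ contributes $1-g$.

\subsection{Specialization}
The locus $\{v=0,\ y=\rho(w)\}$ is regularly embedded in $\cS$. By Proposition \ref{rep} it meets $\cZ$ inside $\rho^{-1}(Z)$. Its Gysin map, followed by the inverse of $\rho^*$, defines
\[
\spe:A_i(\cZ)\to A_{i+1}(Z).
\]
This map is defined with integer coefficients too. The next statement is the twistor description of reduced classes (cf.\ \cite{KT}).

\begin{prop}\label{spec}
If $\cM$ parametrizes a single object, then $[\cM]^{\vir}$ specializes to the reduced class $[M]^{\vir}$. If it parametrizes $k\geqslant2$ objects, then $[\cM]^{\vir}$ specializes to zero.
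\end{prop}
\begin{proof}
Virtual classes commute with Gysin pullback along $v=0$. By Proposition \ref{rep}, the result is the flat pullback of $[W]\times\alpha$, where $\alpha$ is the virtual class of $M$ relative to $\BC[[u]]$. Intersecting with $y=\rho(w)$ gives $\rho^*\alpha$.

Since $M$ lies over $u=0$, its relative cone is $\mathfrak c_1\times\cdots\times\mathfrak c_k\times\BA^1$. Here the $\mathfrak c_i$ are the usual cones, and $\BA^1$ is embedded by the obstruction classes of $\kappa$. For pairs, apply \eqref{red} to the sum $K_1\oplus\cdots\oplus K_k$ of the trivial line bundles spanned by these classes. For maps, the cosection is non-zero on the class of $\kappa$, so each $K_i$ is a complement to its kernel. In both cases $\BA^1$ is the diagonal in $\bigoplus K_i$. Hence $\alpha$ is the product of the reduced classes capped with $e(\oO^{\oplus(k-1)})$.
\end{proof}

\subsection{Connected contributions}
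Let $\cP^{(k)}$ parametrize $k$-tuples of non-zero $Z_t$-stable pairs of weight 1 with total Euler characteristic $n$. Each member has $\chi<td$, so only finitely many numerical types occur. Define
\[
\sL_n=\sum_{k\geqslant1}\frac{(-1)^{k-1}}{k}\,\pi_*[\cP^{(k)}]^{\vir}\in A_n(\cZ).
\]
Proposition \ref{spec} gives
\begin{equation}\label{spL}
\spe(\sL_n)=\pi_*[P^t_n(X,\beta)]^{\vir}.
\end{equation}

\begin{prop}\label{conn}
The classes $[\cP^{(k)}]^{\vir}$ have cycle representatives for which, in the sum defining $\sL_n$, the prime cycles with generically disconnected total support cancel.
\end{prop}
\begin{proof}
We use a geometric form of the Mayer cluster expansion. Define an arrow between two tuples to be a matrix of pairs, possibly zero, whose entries are disjoint within each row and within each column. Its source is the tuple of row unions and its target the tuple of column unions. Both maps are \'etale, since decompositions into open and closed parts lift uniquely over nilpotent thickenings. Arrows compose by common refinement.

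The quotient of $\coprod_k\cP^{(k)}$ by this groupoid is a non-separated Deligne-Mumford stack $\widetilde\cP$ of finite type over $\cS$. Its geometric points are multisets of connected stable pairs, which may meet each other. The obstruction theories and orientations descend to it.

We construct a cycle on $\widetilde\cP$ whose pullbacks represent the virtual classes. Take an irreducible component of the intrinsic normal cone, with support $U$. Write $\BT|_U$ locally as $V\to E\to V^\vee$. After blowing up a Fitting ideal of $\operatorname{coker}(V\to E)$, the saturated image $K$ of $V$ is a subbundle. Then $E'=K^\perp/K$ is $h^1(\BT)$ modulo torsion, so it is a globally defined oriented orthogonal bundle. The generic fibre of our component closes up to an isotropic cone $\mathfrak c'\subset E'$. By \eqref{red}, the contribution of this component on any chart is the pushforward of $\sqrt e(E',\mathsf s)[\mathfrak c']$. This class is built from blow-ups, quadric bundles and first Chern classes \cite[\S\S3--4]{KiP}. Choose rational sections of powers of the line bundles involved, over $\widetilde\cP$. Summing over components with their multiplicities gives the required cycle.

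Let $U'$ be a prime cycle in it. Form the intersection graph of the connected pairs at its geometric generic point. The degree $c_k$ of $\cP^{(k)}\to\widetilde\cP$ over this point is the number of proper colourings of the graph using exactly the colours $1,\ldots,k$. So $U'$ enters $\sL_n$ with the factor $\sum_k(-1)^{k-1}c_k/k$. This is the linear coefficient of the chromatic polynomial $\sum_kc_k\binom xk$. For a disconnected graph that polynomial is divisible by $x^2$.
\end{proof}

\section{Stable pairs in the family}\label{sec:pairs}

\begin{lem}\label{ell}
Let $C$ have type (c). Every $Z_t$-stable pair supported on $C$ has $\chi\geqslant0$. Those with $\chi=0$ and multiplicity $m$ correspond to the plane partitions of $m$. At each of them $\BT=0$ and the orientation is positive.
\end{lem}
\begin{proof}
Let $C'$ be a curve supported on $C$. The graded pieces of $\oO_{C'}$ for the $I_C$-adic filtration are quotients of the $\Sym^kN^\vee$. Each of these bundles is a sum of distinct line bundles of degree 0. So $\chi(\oO_{C'})\geqslant0$. Equality holds exactly when the associated graded defines a monomial curve in the total space of $N$, that is, a curve whose fibre is a monomial subscheme $\lambda\subset\BA^3$. In that case $\oO_{C'}$ is semistable of slope 0 and gives a stable pair. By \eqref{chi} there are no other stable pairs with $\chi\leqslant0$.

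At a monomial curve, $\BT$ is the cohomology of the complex on $C$ associated with
\[
H_\lambda=\RHom_{\BA^3}(I_\lambda,I_\lambda)_0[1]=T_\lambda\oplus T_\lambda^\vee[-1],\qquad T_\lambda=T_\lambda\Hilb^m(\BA^3),
\]
viewed as a representation of the maximal torus of $\mathrm{SL}_3$. By \cite[Lem.~4.1]{BF2}, $T_\lambda$ has no zero weight and $\dim T_\lambda\equiv m\bmod2$. Thus $\BT=0$. So the monomial curve extends uniquely to all orders along the deformation to the normal cone of $C$. The extension is homogeneous for the scaling action. It therefore comes from the Rees module of a unique curve $C'$ in the original 4-fold, and $\BT=0$ there as well.

It remains to find the sign at a monomial curve. Let $(L_1,L_2)$ vary in $\mathrm{Pic}^0(C)^2$. The bundle associated with $T_\lambda$ gives a Lagrangian throughout this family, which is zero at our point. So we must show that for $C\times\lambda\subset C\times\BA^3$ the orientation is that of $\RG(\oO_C)\otimes T_\lambda$. For reduced $\lambda$ this holds by Proposition \ref{ori}. For both reduced and monomial $\lambda$, this orientation is $(-1)^{\dim T_\lambda}=(-1)^m$ times that of the Lagrangian $H^0(\oO_C)\otimes H_\lambda$. The latter is defined in a family over $\Hilb^m(\BA^3)$, which is connected.
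\end{proof}

\begin{prop}\label{pairs}
We have $\sL_n=0$ for $n\geqslant2$, and
\[
\sL_1=\sR(1),\qquad \sL_0=\sum_{k\geqslant1}\frac{\sigma_2(k)}{k}\,\sE(k).
\]
\end{prop}
\begin{proof}
By Proposition \ref{conn}, we need only consider tuples with connected support $C$ over points of dimension $n$. For $n\geqslant2$ there are none, by Proposition \ref{trans}.

If $n=1$, then $C$ has type (a). The bundles $\Sym^kN^\vee$ are globally generated, so a curve supported on $C$ has Euler characteristic at least its multiplicity. By \eqref{chi}, the tuple is the single pair $\oO_C$, which is stable as $t>1/d$. It is unobstructed, and its coefficient is $+1$ by Proposition \ref{ori}.

Let $n=0$. In types (a) and (b), $H^1(\Sym^kN^\vee)=0$ for all $k\geqslant0$. So every non-empty curve $C'$ supported on $C$ has $H^1(\oO_{C'})=0$ and $\chi(\oO_{C'})\geqslant1$. By \eqref{chi} these types do not occur. In type (c), Lemma \ref{ell} shows that every member of the tuple has $\chi=0$ and that each tuple counts $+1$. With MacMahon's function $M(q)=\prod_j(1-q^j)^{-j}$, the generating series by multiplicity is
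\[
\sum_{k\geqslant1}\frac{(-1)^{k-1}}k(M(q)-1)^k=\log M(q)=\sum_{m\geqslant1}\frac{\sigma_2(m)}m\,q^m.\qedhere
\]
\end{proof}

\section{Stable maps in the family}\label{sec:gw}

Let $\sG_g(k)\in A_{1-g}(\cZ)$ be the pushforward of the virtual class of unmarked genus $g$ stable maps with weight $k$. We use the multiple cover integrals \cite{GP}
\begin{equation}\label{mc}
\int_{[\overline M_{g,0}(\BP^1,l)]^{\vir}}e\big(H^1(f^*\oO(-1))^{\oplus2}\big)=
\begin{cases}l^{-3},&g=0,\\ 1/(12l),&g=1.\end{cases}
\end{equation}

\subsection{Rational curves}
\begin{lem}\label{cover}
Let $C$ have type (a) or (b), and let $f:\Sigma\to C$ be a surjective stable map. Every infinitesimal deformation of $f$ in $\cX$ factors through a unique deformation of $C$. In particular, $f$ is a limit of embeddings of $\BP^1$ only if it is an isomorphism.
\end{lem}
\begin{proof}
Argue by induction over small extensions. The curve $C$ lifts because $H^1(N)=0$. The failure of $f$ to factor through a chosen lift lies in $H^0(\Sigma,f^*N)=H^0(C,N)$, so it is corrected by a unique change of the lift. If $f$ is a limit of embeddings, the resulting family of conics is irreducible and $f$ has degree one onto it.
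\end{proof}

Let $\cR(k)$ parametrize curves of type (a) or (b) with weight $k$, and let $q:\cC\to\cR(k)$ be the universal curve. It is smooth over $B$ of relative dimension 1. By Proposition \ref{trans} and Lemma \ref{cover}, it is proper over $\cS$ after removing a closed subset of negative dimension.

The section of $N$ vanishes nowhere and smooths the node. So the nodal curves form a reduced divisor $\delta$, the space $\cC$ is smooth over $B$, and $T_{\cC/B}\to T_\cX$ is a subbundle. The quotient $\nu$ is $N/\oO$ on each fibre, so $\mathbf Rq_*\nu=0$. Put $K=c_1(\Omega_{\cR(k)/B})$ and
\[
\sK(k)=\pi_*K,\qquad \sC(k)=\pi_*q_*c_2(T_\cX).
\]

\begin{lem}\label{chern}
We have $q_*c_2(\nu)=-K$, $q_*c_2(N)=K$ and $\sC(k)=\sK(k)+\sM(k,k)$.
\end{lem}
\begin{proof}
Put $\psi=c_1(\omega_q)$. Then $q_*\psi=-2$, $q_*\psi^2=-\delta$ and $c_1(\nu)=\psi+K$. Grothendieck-Riemann-Roch for $\nu-\oO^{\oplus2}$ gives
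\[
q_*c_2(\nu)=\tfrac12\,q_*\big((\psi+K)K\big)=-K.
\]
Since $c_2(N)=c_2(\nu)-K(\psi+K)$, we get $q_*c_2(N)=K$. Finally $q_*c_2(T_{\cC/B})=\delta-2K$ and $q_*(\psi+K)^2=-\delta-4K$, so
\[
q_*c_2(T_\cX)=(\delta-2K)+(\delta+4K)-K=K+2\delta.
\]
The components of a nodal curve can be ordered in two ways, so $\pi_*(2\delta)=\sM(k,k)$.
\end{proof}

Let $\sG_0^c(k)$ be the pushforward of $\mathrm{ev}^*c_2(T_\cX)$ capped with the virtual class of one-pointed genus 0 maps of weight $k$. Let $\sI(i,j)$ be the class of pairs of such maps, with weights $i,j$, cut by the diagonal of $\cX$. Let $\sI^\circ(i,j)$ be defined in the same way, using the fundamental class of the closure of the locus of disjoint pointed curves of type (a).

\begin{prop}\label{g0}
We have
\[
\sG_0(k)=\sum_l\frac{\sR(kl)}{l^3},\qquad
\sG_0^c(k)=\sum_l\frac{\sC(kl)}{l^2},\qquad
\sI(i,j)=\sum_{l,l'}\frac{\sI^\circ(il,jl')}{(ll')^2}.
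\]
\end{prop}
\begin{proof}
Before inserting $c_2$ or the diagonal, push the three virtual classes forward to $\cS$, $Y$ and $Y\times_\cS Y$ respectively, where $Y\subset\cX$ contains all the curves. They have dimensions $1$, $2$ and $4$. By Proposition \ref{trans}, the images of the moduli spaces have at most these dimensions, with equality only for disjoint curves of type (a). So the pushforwards are determined at those points. There, by Lemma \ref{cover} and \eqref{mc}, an $l$-fold cover contributes $l^{-3}$, or $l^{-2}$ with a marking. Chern classes and Gysin maps commute with pushforward.
\end{proof}

\subsection{Meeting curves}
Write $\alpha\equiv\alpha'$ if $\spe(\alpha)=\spe(\alpha')$.

\begin{prop}\label{meet}
We have $\sC(k)\equiv\sum_{l\geqslant1}\varphi(l)\,\sK(kl)$.
\end{prop}
\begin{proof}
By Proposition \ref{spec}, $\sI(i,j)\equiv0$. By Proposition \ref{g0} and descending induction, $\sI^\circ(i,j)\equiv0$.

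We compute $\sI^\circ(i,j)$ as an excess intersection, as in \cite{KP}. The union of two meeting curves $C_1,C_2$ is connected, so we may assume it has type (a) or (b). By Lemma \ref{cover} both curves are embedded. The space of pairs is smooth over $B$ there, and the intersection has four parts.
\begin{itemize}
\item $C_1=C_2$. The intersection is clean with excess bundle $\nu$. It contributes $-\sK(i+j)$ by Lemma \ref{chern}.
\item $C_1,C_2$ are the components of a curve of type (b). This locus is \'etale over $B$ and contributes $\sM(i,j)$.
\item $C_1$ has type (b) and $C_2$ is one of its components. We have $\nu|_{C_2}=\oO\oplus\oO(-1)$, where $\nu$ belongs to the family of $C_1$. By the condition on $N\to T^1$, the section of $N_{C_2}$ maps to a nowhere vanishing section of $\nu|_{C_2}$. So the intersection is clean along $C_2$ with excess bundle $\oO(-1)$. It contributes $-\sM(i+j,j)$.
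\item The symmetric case contributes $-\sM(i,i+j)$.
\end{itemize}
Therefore
\[
\sM(i,j)-\sM(i+j,j)-\sM(i,i+j)\equiv\sK(i+j).
\]
Sum this over $(i,j)=(ka,kb)$ with $a,b\geqslant1$ coprime. Every coprime pair other than $(1,1)$ is uniquely of the form $(a+b,b)$ or $(a,a+b)$, so the left side telescopes to $\sM(k,k)$. For $l\geqslant2$ there are $\varphi(l)$ coprime pairs with sum $l$. Hence $\sM(k,k)\equiv\sum_{l\geqslant2}\varphi(l)\sK(kl)$. Apply Lemma \ref{chern}.
\end{proof}

\subsection{Genus 1}
The following is the formula of \cite{KP} at the level of cycles.

\begin{prop}\label{g1}
We have $\displaystyle\sG_1(k)=\sum_{l\geqslant1}\Big(\frac{\sigma_1(l)}l\,\sE(kl)-\frac1{24\,l}\,\sK(kl)\Big)$.
\end{prop}
\begin{proof}
By Proposition \ref{trans} we may assume that the image $C$ of the map has type (a), (b) or (c). In type (c), the maps of degree $l$ are unramified covers. They are unobstructed and rigid because $H^*(f^*N)=0$. There are $\sigma_1(l)$ of them, each with $l$ automorphisms.

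In types (a) and (b), $N^\vee$ is generated by its five dimensional space of sections. A general plane $\cW\subset H^0(N^\vee)$ gives a surjection $T_\cX|_C\to\cW^\vee\otimes\oO_C$. Call such planes \emph{good}. A good plane gives a surjection
\[
H^1(\Sigma,f^*T_\cX)\to H^1(\oO_\Sigma)\otimes\cW^\vee .
\]
This map kills all obstruction classes. Indeed, since $H^1(\Sym^jN^\vee)=0$ for $j\geqslant0$, every section of $N^\vee$ is the differential of a function on the formal neighbourhood of $C$, and this function extends over any Artin base. Maps from $\Sigma$ to $\BA^1$ are constant, hence unobstructed.

So, for a family of good planes, the reduced normal cone lies in the kernel. Let $\lambda_1$ be the Hodge class. As $\lambda_1^2=0$, the virtual class has the form
\begin{equation}\label{factor}
\big(c_2(\cW)+\lambda_1\,c_1(\cW)\big)\cap\alpha,
\end{equation}
where $\alpha$ is the intersection of the cone with the zero section of the kernel.

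By Lemma \ref{cover}, the maps onto curves of type (b) with different degrees on the two components form an open and closed substack. It lies over a locus of dimension 0. At the generic points of that locus we may take $\cW$ constant, so \eqref{factor} vanishes.

The remaining maps are the covers of degree $l$ of the fibres of $\cC\to\cR(kl)$. Their virtual class pushes forward to a divisor class on $\cR(kl)$. Let $G\subset\mathrm{Gr}(2,q_*N^\vee)$ be the open set of good planes. It meets every fibre, and its complement in the generic fibre is an irreducible divisor. So pullback to $G$ is injective on rational divisor classes.

Over $G$, the quotient $N^\vee/\cW$ is a line bundle of fibre degree 2. Lemma \ref{chern} gives $K=q_*c_2(N)=2c_1(\cW)$. The class $\alpha$ has dimension $\dim G+1$, so it pushes forward to zero on $G$. The class $\lambda_1\alpha$ pushes forward to a multiple of $[G]$, which we compute at a curve of type (a). There $\alpha=e(\mathcal F)\cap[\overline M_{1,0}(\BP^1,l)]^{\vir}$, where
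\[
\mathcal F=\ker\big(H^1(f^*N)\to H^1(\oO_\Sigma)^{\oplus2}\big).
\]
Since $N=\oO\oplus\oO(-1)^{\oplus2}$, we have $-\lambda_1e(\mathcal F)=e(H^1(f^*\oO(-1))^{\oplus2})$. By \eqref{mc} the multiple is $-1/(12l)$. Thus \eqref{factor} pushes forward to $-c_1(\cW)/(12l)=-K/(24l)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Write $\langle\alpha\rangle=\int_{\spe(\alpha)}\prod_{i=1}^l\tau(\gamma_i)$. By \eqref{spL}, $P^t_{n,\beta}(\gamma_1,\ldots,\gamma_l)=\langle\sL_n\rangle$. Part (1) follows from Proposition \ref{pairs}.

Multiplying a cycle by $k$ multiplies each $\tau(\gamma_i)$ by $k$. So Proposition \ref{spec} gives
\[
\langle\sG_g(k)\rangle=k^l\,\GW_{g,\beta/k}(\gamma_1,\ldots,\gamma_l).
\]
Comparing Proposition \ref{g0} with \eqref{def0}, by descending induction on $k$, we get $\langle\sR(k)\rangle=k^l\,n_{0,\beta/k}(\gamma_1,\ldots,\gamma_l)$. Since $\sL_1=\sR(1)$, this proves (2).

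Now take a single insertion $\gamma\in H^4(X,\BZ)$. We have $\langle\sG_0^c(k)\rangle=k\,\GW_{0,\beta/k}(\gamma,c_2(X))$, and the same induction gives $\langle\sC(k)\rangle=k\,n_{0,\beta/k}(\gamma,c_2(X))$. The Dirichlet series of $\varphi$ is $\zeta(s-1)/\zeta(s)$, so the Dirichlet convolution of $b(j)/j$ with $\varphi(j)$ is $1/j$. Propositions \ref{meet} and \ref{g1} therefore give
\[
\sG_1(k)\equiv\sum_{j\geqslant1}\Big(\frac{\sigma_1(j)}j\,\sE(kj)-\frac{b(j)}{24\,j}\,\sC(kj)\Big).
\]
Comparing with Definition \ref{def1}, we get $\langle\sE(k)\rangle=k\,n_{1,\beta/k}(\gamma)$. Proposition \ref{pairs} now gives the first equality in (3). For the second, convolve Definition \ref{def1} with $k\varphi(k)$, whose Dirichlet series is $\zeta(s-2)/\zeta(s-1)$. This turns $\sigma_1$ into $\sigma_2$, and $b$ into the constant function 1.

Finally, $n_{0,\beta}=\langle\sR(1)\rangle$ and $n_{1,\beta}=\langle\sE(1)\rangle$. The cycles $\sR(1)$ and $\sE(1)$, the map $\spe$ and the classes $\tau(\gamma_i)$ are all defined over $\BZ$. So these numbers are integers. \qed

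\end{document}
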